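\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\def\Goo{G_{\infty}}
\def\Koo{K_{\infty}}
\def\Htw{\widetilde{H}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\PGL{\mathrm{PGL}}
\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\R{\mathbf{R}}
\def\F{\mathbf{F}}
\def\G{\mathbf{G}}
\def\A{\mathbf{A}}
\def\T{\mathbf{T}}
\def\OL{\mathcal{O}}
\def\He{\mathcal{H}}
\def\K{\mathcal{K}}
\def\La{\Lambda}
\def\p{\mathfrak{p}}
\def\q{\mathfrak{q}}
\def\n{\mathfrak{n}}
\def\m{\mathbf{m}}
\def\tf{\mathrm{tf}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ad}{ad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
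\numberwithin{equation}{section}

\title{Lower Bounds for the Completed Homology\\ of $\GL_2$ over an Arbitrary Number Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $F$ be a number field of degree $r$ with $r_2>0$ complex places, and let
$p\ge 5$ be a prime which splits completely in $F$. Calegari and Emerton~\cite{CE1}
obtained a power saving for the rational Betti numbers in the $p$-adic congruence
tower for $\GL_2$ over $F$ by showing that its completed homology has positive
codimension. They later conjectured that this codimension is exactly
$r_2$~\cite{CE3}. In this note we prove, with no further hypothesis on $F$, that it
is at most $r_2$, and we describe the $p$-adic families of eigenforms which are
responsible for this.

To state the results, let $D$ be a quaternion algebra over $F$ which is split at
the primes above $p$, and let $\G$ be the adjoint group of $D^{\times}$. Put
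$\Goo=\G(\R\otimes_{\Q}F)$, a Lie group of dimension $3r$, and choose a maximal
compact subgroup $\Koo$. Let $q_0$ be the number of infinite places at which $D$ is
split. Write $G=\prod_{v|p}\PGL_2(\Q_p)$ and $K=\prod_{v|p}\PGL_2(\Z_p)$, and let
$K_k\subset K$ be the principal congruence subgroup of level $p^k$. Having fixed a
tame level $K^p$, we set
$$Y_k=\G(F)\backslash \G(\A_F)/\Koo K^pK_k ,$$
and denote its volume by $V_k$, so that $V_k\asymp p^{3rk}$. Let $L$ be a finite
extension of $\Q_p$, which we enlarge whenever convenient, with ring of integers
$\OL$, uniformizer $\varpi$ and residue field $\F$. The completed homology groups
$$\Htw_n=\varprojlim_k H_n(Y_k,\OL)$$
are finitely generated $\OL[[K]]$-modules with an action of $G$.

\begin{theorem}
\label{theorem:main}
Let $\G=\PGL_2$. If $K^p$ is sufficiently small, then $\Htw_{q_0}$ has codimension
at most $r_2$, and
$$\dim H_{q_0}(Y_k,\F_p)\gg V_k^{\,1-r_2/\dim(\Goo)}$$
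as $k\rightarrow\infty$, the implied constant depending on $F$, $p$ and $K^p$.
\end{theorem}

The exponent is the one predicted in~\cite{CE3}, and it is never less than $5/6$.
Theorem~\ref{theorem:main} comes from a more precise statement about Hecke
algebras. By the work of Pa\v{s}k\=unas, recalled in Section~\ref{section:local},
the action of $G$ gives rise to an action on $\Htw_n$ of deformation rings of
two-dimensional pseudorepresentations of $\Gal(\overline{\Q}_p/\Q_p)$, one for each
$v|p$. These serve as the Hecke operators at $p$. We let $\T_n$ be the algebra of
endomorphisms of $\Htw_n$ generated by these rings together with the usual Hecke
operators at the good primes, and we put $\T=\T_{q_0}$. Each $\T_n$ is a complete
semilocal Noetherian ring.

\begin{theorem}
\label{theorem:second main}
Let $\pi$ be an infinite-dimensional cuspidal automorphic representation of
$\G(\A_F)$ of cohomological type. Suppose that $\pi_v$ is supercuspidal for every
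$v|p$, and that $(\pi_f^p)^{K^p}$ is one-dimensional. Then there is a maximal ideal
$x$ of $\T[1/p]$, with the same Hecke eigenvalues as $\pi$, whose completed local
ring has the form
$$\widehat{\T}_x\simeq L[[u_1,\dots,u_{2r}]]/(f_1,\dots,f_{r_2}),$$
where the $f_i$ are not all zero. In particular,
$$2r-r_2\le \dim\widehat{\T}_x\le 2r-1 .$$
If $r_2=1$, then the system of eigenvalues $x$ does not occur in $\T_n$ for any
$n\ne q_0$.
\end{theorem}

When $\G=\PGL_2$, the condition on $K^p$ is met by taking the level of the newvector.
For three-manifolds one can treat all components at once, including those which
contain no classical point and any which may lie in characteristic $p$.

\begin{theorem}
\label{theorem:third main}
Suppose that the $Y_k$ are hyperbolic three-manifolds, that is, $q_0=r_2=1$. Then
every irreducible component of $\Spec\T$ has dimension $2r$.
\end{theorem}

We now compare these statements with what was known, and say what they leave open.

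If $\pi$ had a Galois representation, then by Mazur's argument~\cite{Mazur} its
deformation space with fixed determinant would have dimension at least $2r-r_2$.
Equality is a non-abelian analogue of Leopoldt's conjecture. Its automorphic
counterpart is Emerton's conjecture~\cite{Em3} that the big Hecke algebra has Krull
dimension $1+2r-r_2$. Thus Theorem~\ref{theorem:second main} gives Mazur's
inequality on the automorphic side, and when $r_2=1$ both it and
Theorem~\ref{theorem:third main} give the conjectured dimension. For a general
number field no Galois representations are available, and our proofs use no global
Galois theory.

Lower bounds of this shape are known for families of finite slope, by work of
Hida~\cite{Hida} in the ordinary case and of Hansen and Newton~\cite{Hansen} in
general. The expected dimension of those families is $r-r_2$, which is too small to
account for the conjectured size of completed homology, and they do not contain the
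forms of Theorem~\ref{theorem:second main}. For completed homology itself, the case
of hyperbolic three-manifolds was analyzed in~\cite{CE2} and~\cite{CE3} by means of
Poincar\'e duality. Gee and Newton~\cite{GN} relate the codimension conjecture to
big $R=\T$ theorems by patching. Their method assumes the conjectures of Calegari
and Geraghty~\cite{CG} on the existence of Galois representations for torsion
classes and on the vanishing of mod $p$ homology outside a range of degrees. Over
totally real fields, Pa\v{s}k\=unas~\cite{Pa3} and Pan~\cite{Pan} used the
representation theory of $\GL_2(\Q_p)$ to compare the dimension of a Hecke algebra
with that of an Iwasawa module. Lemma~\ref{lemma:dimension} below is a version of
their comparison and of that in~\cite{GN}, and Theorem~\ref{theorem:third main}
follows on combining it with the duality argument of~\cite{CE2}.

Our results fall short of the full conjectures in three ways. When $r_2\ge2$, we do
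not improve the bound ``codimension at least one'' of~\cite{CE1}. We do not prove
that $\Htw_{q_0}$ is $p$-torsion free, so even for $r_2=1$ we have no upper bound on
mod $p$ Betti numbers to match Theorem~\ref{theorem:main}. Lastly, we do not show
that the Hecke operators away from $p$ generate a dense subring of $\T$, as
local-global compatibility would predict.

The proof of Theorem~\ref{theorem:second main} rests on a principle familiar
from~\cite{CG} and~\cite{Hansen}: homology which occupies few degrees is cut out by
few equations. The new point is that this principle can be applied in characteristic
zero, at a single supercuspidal point, and without patching. Near such a point,
completed homology becomes a finite module over a power series ring in $3r$
variables, and passing to classical forms of the weight and type of $\pi$ amounts to
setting $2r$ of the variables equal to zero. The contributions of $\pi$ to classical
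homology in degrees $q_0$ and $q_0+1$ have dimensions $1$ and $r_2$. The first gives
the number of generators of our module, and the second bounds the number of
relations.

\section{Iwasawa Theory}

Let $\La=\OL[[K_2]]$, with maximal ideal $\n$. The group $K_2$ is uniform and
$[K_2,K_2]\subseteq K_2^{p^2}$, so the graded ring of $\La$ for the $\n$-adic
filtration is a commutative polynomial ring over $\F$ in $3r+1$ variables. We recall
some standard consequences (see \cite{Ven} and \cite{GN}, Appendix~A). The
Artin--Rees lemma holds for $\n$. If $N$ is a finitely generated $\La$-module, then
the length of $N/\n^jN$ is a polynomial in $j$ for large $j$. We denote its degree by
$\delta(N)$, with $\delta(0)=-\infty$. The function $\delta$ takes a short exact
sequence to the maximum over its two ends, and the coefficient of $j^s$ is additive
on modules with $\delta\le s$. The {\em codimension} of $N$ is
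$$3r+1-\delta(N)=\min\{i:\Ext^i_{\La}(N,\La)\ne0\}.$$
In particular, $N$ is a torsion module exactly when $\delta(N)\le 3r$. We write
$N_{\tf}$ for the maximal $\OL$-torsion free quotient of $N$.

\begin{lemma}
\label{lemma:cut}
Let $t$ be an endomorphism of a finitely generated $\La$-module $N$.
\begin{enumerate}
\item If $t$ is injective, then $\delta(N/tN)\le\delta(N)-1$.
\item If $t$ is nilpotent on $N/\n N$, then $\delta(N/tN)\ge\delta(N)-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim follows from the additivity of leading coefficients. For the second,
suppose that $t^cN\subseteq\n N$. Then $t^{cj}N\subseteq\n^jN$, so $N/\n^jN$ is
filtered by $cj$ quotients of $N/(tN+\n^jN)$. Now compare lengths.
\end{proof}

The next lemma passes from the top of a tower to its finite layers, in a given
degree.

\begin{lemma}
\label{lemma:growth}
Let $C$ be a complex of finitely generated $\La/\varpi$-modules, and suppose that
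$\delta(H_n(C))\ge s\ge 0$. Then the complex of coinvariants satisfies
$\dim_{\F}H_n(C_{K_k})\gg p^{sk}$ as $k\rightarrow\infty$.
\end{lemma}

\begin{proof}
Put $j=p^{k-2}$. Every element of $K_k$ is a $j$th power in $K_2$, and
$g^j-1=(g-1)^j$ modulo $p$. Hence $C_{K_k}=C/IC$ for an ideal $I\subseteq\n^j$ of
$\La/\varpi$. Let $Z_n$ be the module of $n$-cycles of $C$. A class in the kernel of
$H_n(C)\rightarrow H_n(C/IC)$ is represented by an element of $Z_n\cap\n^jC_n$. By
Artin--Rees, this intersection lies in $\n^{j-c}Z_n$ for some $c$ independent of $k$.
The dimension of $H_n(C/IC)$ is therefore at least that of
$H_n(C)/\n^{j-c}H_n(C)$, which is $\gg j^s$.
\end{proof}

\section{Representations of $\PGL_2(\Q_p)$}
\label{section:local}

By an {\em admissible module} we mean the Pontryagin dual of an admissible smooth
representation of $G$ on a torsion $\OL$-module. Such a module is finitely generated
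over $\La$. We write $G_v$ and $K_v$ for the factors of $G$ and $K$ at $v$.

The category dual to the locally admissible smooth representations of $G_v$ is a
product of blocks, and the blocks for $G$ are the products of blocks for the $G_v$.
An admissible module is Noetherian, and so it involves only finitely many blocks. For
each $v$ we fix a finite set of blocks, large enough for the modules under
consideration, and we enlarge $L$ so that their simple objects are absolutely simple.
There are finitely many of these simple objects. Let $P_v$ be the sum of their
projective envelopes, and let $E_v=\End(P_v)$. Each block corresponds to a semisimple
two-dimensional mod $p$ representation of $\Gal(\overline{\Q}_p/\Q_p)$. We let $R_v$
be the product of the associated pseudodeformation rings with cyclotomic determinant.
Let $P$, $E$ and $R$ be the completed tensor products over $\OL$ of the $P_v$, the
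$E_v$ and the $R_v$. The ring $R$ is complete, semilocal and Noetherian.

The following is proved in~\cite{Pa1} for a single factor; see also~\cite{PT}. The
passage to products is carried out in \cite{GN}, Appendix~B, and \cite{Pan}, \S3.

\begin{theorem}[Pa\v{s}k\=unas]
\label{theorem:paskunas}
The functor $N\mapsto\m(N):=\Hom_G(P,N)$ is an equivalence between the chosen blocks
and the category of pseudocompact right $E$-modules, with inverse
$m\mapsto m\,\widehat{\otimes}_E\,P$. There is a homomorphism from $R_v$ to the centre
of $E_v$ which makes $E_v$ a finitely generated $R_v$-module. The module $P$ is
projective as a pseudocompact $\OL[[K]]$-module.
\end{theorem}

If $N$ is admissible, then its cosocle has finite length. By Nakayama's lemma,
$\m(N)$ is then finitely generated over $E$, and hence over $R$. It follows that
$\End_G(N)$ is a finite $R$-algebra.

A simple object for $G$ is a completed tensor product of simple objects for the
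$G_v$. Each factor is either a character or infinite-dimensional, and the invariants
of level $p^k$ in an infinite-dimensional irreducible admissible representation of
$G_v$ have dimension $\asymp p^k$~\cite{Morra}. Thus the value of $\delta$ on a simple
object is the number of its infinite-dimensional factors. Let $e_v\in E_v$ be the
projector onto the projective envelopes of the infinite-dimensional simple objects,
and put $e=\otimes_v e_v$. The dimension of an $R$-module will mean the dimension of
its support.

\begin{lemma}
\label{lemma:dimension}
Let $N$ be an admissible module.
\begin{enumerate}
\item We have $\delta(N)\le\dim\m(N)+r$.
\item If $\m(N)e\ne0$, then $\delta(N)\ge\dim\m(N)e+r$.
\item If $\m(N)e=0$, then $\delta(N)\le 3r-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), choose a system of parameters $t_1,\dots,t_s$ for $\m(N)$ in the Jacobson
radical of $R$. These elements are nilpotent on the finite module $N/\n N$. The
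quotient $N/(t_1,\dots,t_s)N$ has finite length as a representation of $G$, and so
has $\delta\le r$. Now apply Lemma~\ref{lemma:cut}(2) $s$ times.

We prove (2) by induction on $s=\dim\m(N)e$. Since $\m(N)e\ne0$, the module $N$ has
a simple subquotient all of whose factors are infinite-dimensional. This settles the
case $s=0$. If $s>0$, choose a prime $\q$ in the support of $\m(N)e$ with
$\dim R/\q=s$. Let $N'$ be the quotient of $N$ for which $\m(N')$ is the maximal
$R/\q$-torsion free quotient of $\m(N)/\q\,\m(N)$. Then $\m(N')e$ is a non-zero
torsion free $R/\q$-module. Take $t\notin\q$ in the Jacobson radical of $R$. It is
injective on $N'$, and $\m(N'/tN')e$ has dimension $s-1$. By
Lemma~\ref{lemma:cut}(1) and induction,
$$\delta(N)\ge\delta(N')\ge\delta(N'/tN')+1\ge s+r .$$

For (3), note that the product of the two-sided ideals $Ee_vE$ is $EeE$, which kills
$\m(N)$. So $N$ has a finite filtration, each graded piece $N'$ of which satisfies
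$\m(N')e_v=0$ for some $v$. For this $v$, the group $\SL_2(F_v)$ acts trivially on
every simple subquotient of $N'$. Being perfect, it acts trivially on every quotient
of $N'$ of finite length, and hence on $N'$. Therefore $N'$ is finitely generated
over the Iwasawa algebra of a group of dimension $3r-3$.
\end{proof}

Now fix, for each $v|p$, a supercuspidal representation $\pi_v$ of $G_v$ and an
irreducible algebraic representation $W_v$ of $\PGL_2$ over $L$. Let $\tau_v$ be the
type of $\pi_v$. This is an irreducible smooth representation of $K_v$ which occurs
exactly once in each unramified twist of $\pi_v$, and in no other irreducible smooth
representation (see Henniart's appendix to~\cite{BM}). Put
$\sigma_v=\tau_v\otimes W_v$, choose a $K_v$-stable lattice $\sigma_v^{\circ}$ in it,
and form the coinvariants
$$M_v=(\sigma_v^{\circ}\otimes_{\OL}P_v)_{K_v}.$$
This is a finitely generated left $E_v$-module, by Nakayama's lemma and the
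admissibility of the simple objects. Modules of this kind were studied in~\cite{Pa2}.
We need only their local structure in characteristic zero, which we extract from the
$p$-adic local Langlands correspondence.

\begin{lemma}
\label{lemma:type}
Let $y$ be a maximal ideal of $R_v[1/p]$ in the support of $M_v$. After enlarging
$L$, there are compatible isomorphisms of completions at $y$,
$$\widehat{R}_{v,y}\simeq L[[a,b,c]],\qquad
\widehat{E}_{v,y}\simeq \mathrm{Mat}_h(\widehat{R}_{v,y}),\qquad
\widehat{M}_{v,y}\simeq\bigl(\widehat{R}_{v,y}/(a,b)\bigr)^h,$$
for some $h\ge1$. The image of $e_v$ in $\widehat{E}_{v,y}$ is non-zero.
\end{lemma}

\begin{proof}
We use the following four results.

(a) Let $m$ be a right $E_v[1/p]$-module of finite dimension over $L$, and let
$\Pi(m)$ be the continuous dual of $m\otimes_{E_v}P_v$. The functor $\Pi$ is an
anti-equivalence onto the admissible unitary Banach representations of $G_v$ of
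finite length belonging to the chosen blocks~\cite{Pa1}. From the definitions,
\begin{equation}
\label{eqn:hom}
\Hom_{K_v}(\sigma_v,\Pi(m))=(m\otimes_{E_v}M_v)^{*}.
\end{equation}

(b) An absolutely irreducible $\Pi$ killed by $y$ is either a subquotient of a
unitary principal series, or corresponds under Colmez's functor to an absolutely
irreducible two-dimensional representation $\rho$ of $\Gal(\overline{\Q}_p/\Q_p)$
with trace $y$. In the second case, $\widehat{R}_{v,y}$ is the deformation ring of
$\rho$ with fixed determinant, and Colmez's functor gives an $R_v$-linear
anti-equivalence between the Banach representations of finite length killed by a
power of $y$ and the $\widehat{R}_{v,y}$-modules of finite length
(\cite{Pa1},~\cite{PT}).

(c) In this second case, $\Pi$ has non-zero locally algebraic vectors if and only if
$\rho$ is potentially semistable with distinct Hodge--Tate weights. They then form the
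tensor product of the smooth representation attached to the Weil--Deligne
representation of $\rho$ and the algebraic representation attached to its weights
(\cite{Colmez},~\cite{Em2}).

(d) Suppose moreover that this smooth representation is supercuspidal. If the
locally algebraic vectors of $\Pi$ lift to locally algebraic vectors in a
self-extension of $\Pi$, then the corresponding self-extension of $\rho$ is de
Rham~\cite{Dos}.

Since $y$ lies in the support of $M_v$, formula~(\ref{eqn:hom}) shows that some
irreducible $\Pi$ killed by $y$ contains $\sigma_v$. After enlarging $L$ we may take
$\Pi$ to be absolutely irreducible. The locally algebraic vectors in a subquotient of
a unitary principal series have no supercuspidal constituent, so we are in the second
case of (b). Comparing determinants shows that $\rho\not\simeq\rho(1)$, so
$H^2(\Q_p,\ad^0\rho)=0$. By the Euler characteristic formula, $\widehat{R}_{v,y}$ is
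a power series ring in three variables. By (a) and (b), the ring $\widehat{E}_{v,y}$
is Morita equivalent to this local ring, and hence is a matrix algebra over it. The
image of $e_v$ is non-zero, since otherwise $\SL_2(\Q_p)$ would act trivially on
$\Pi$, as in the proof of Lemma~\ref{lemma:dimension}(3).

Write $\widehat{M}_{v,y}=S^h$ for an $\widehat{R}_{v,y}$-module $S$. By (c),
$\sigma_v$ occurs exactly once in $\Pi$. So $S$ is cyclic by~(\ref{eqn:hom}), and we
regard it as a quotient ring of $\widehat{R}_{v,y}$. By~(\ref{eqn:hom}) again, a
tangent vector to $S$ is a self-extension of $\Pi$ to which $\sigma_v$ lifts. The
locally algebraic vectors of $\Pi$ are generated by $\sigma_v$, so (d) shows that the
tangent space of $S$ lies in $H^1_g(\Q_p,\ad^0\rho)$. As the Weil--Deligne
representation of $\rho$ is irreducible, this space equals $H^1_f(\Q_p,\ad^0\rho)$,
which is one-dimensional. On the other hand, by~\cite{Kisin} the potentially
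crystalline representations with the same determinant, weights and inertial type as
$\rho$ give a curve through $y$, and by (c) this curve lies in the support of $M_v$.
Thus $\dim S\ge1$, and $S$ is a power series ring in one variable.
\end{proof}

Put $\sigma=\otimes_v\sigma_v$ and $M=\widehat{\otimes}_vM_v$. For an admissible
module $N$, the continuous homology groups $H_i(K,\sigma\otimes_{\OL}N)$ are
$L$-vector spaces. The next lemma computes them by commutative algebra.

\begin{lemma}
\label{lemma:koszul}
Let $N$ be an admissible module, and let $T$ be a commutative $R$-subalgebra of
$\End_G(N)$. Let $Z\subseteq\Spec T[1/p]$ be the preimage of the support of $M$.
\begin{enumerate}
\item Each $H_i(K,\sigma\otimes N)$ is a finitely generated $T[1/p]$-module supported
on $Z$. For $i=0$ the support is all of $Z$.
\item Let $x$ be a closed point of $Z$. After enlarging $L$, there are elements
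$u_1,\dots,u_{2r}$ in the maximal ideal of $\widehat{T}_x$, and a faithful finitely
generated $\widehat{T}_x$-module $Q$, such that for every $i$ the completion of
$H_i(K,\sigma\otimes N)$ at $x$ is the Koszul homology $H_i(u_1,\dots,u_{2r};Q)$.
\item For such an $x$ we have $\delta(N_{\tf})\ge\dim\widehat{T}_x+r+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ring $E$ is Noetherian, so $\m(N)$ has a resolution by free $E$-modules of finite
rank. By Theorem~\ref{theorem:paskunas}, this gives a resolution of $N$ by finite sums
of copies of $P$, which are projective over $\OL[[K]]$. Hence, functorially in $N$,
$$H_i(K,\sigma\otimes N)=\Tor_i^E(\m(N),M)[1/p].$$
These modules are finitely generated and supported on $Z$.

Let $x$ be a closed point of $Z$, lying over the maximal ideal $y$ of $R[1/p]$.
Taking the product of the isomorphisms of Lemma~\ref{lemma:type}, we find that
$\widehat{R}_y$ is a power series ring in variables $a_v,b_v,c_v$, that
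$\widehat{E}_y=\mathrm{Mat}_h(\widehat{R}_y)$ for some $h$, and that
$\widehat{M}_y=(\widehat{R}_y/(u_1,\dots,u_{2r}))^h$, where the $u_i$ are the $a_v$
and the $b_v$. The completion of $\m(N)$ at $x$ therefore has the form $Q^h$. The
module $Q$ is faithful over $\widehat{T}_x$, because $\m(N)$ is finitely generated
and faithful over $T$. Completion is exact, so the completed $\Tor$ groups are
$\Tor_i^{\widehat{R}_y}(Q,\widehat{R}_y/(u_1,\dots,u_{2r}))$. This proves (2). For
$i=0$ this group is non-zero by Nakayama's lemma. As $T[1/p]$ is a Jacobson ring, the
closed points are dense in $Z$, and (1) follows.

Finally, $e$ is a non-zero idempotent of $\mathrm{Mat}_h(\widehat{R}_y)$, so the
completion of $\m(N_{\tf})e$ at $x$ is a non-empty sum of copies of $Q$. The support
of $\m(N_{\tf})e$ in $\Spec T$ thus contains every prime contained in $x$. It also
contains the maximal ideal of $T$ to which $x$ specializes. Its dimension is
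consequently at least $\dim\widehat{T}_x+1$, and (3) follows from
Lemma~\ref{lemma:dimension}(2).
\end{proof}

\section{Homology of Arithmetic Quotients}
\label{section:homology}

We keep the notation of the introduction. The group $K_2$ is torsion free, so $Y_2$
is a manifold and $Y_k\rightarrow Y_2$ is a covering with group $K_2/K_k$. A finite
cell complex homotopy equivalent to $Y_2$ gives a bounded complex $C$ of finite free
$\La$-modules such that $C_{K_k}$ computes $H_*(Y_k,\OL)$ and $H_n(C)=\Htw_n$. Each
$\Htw_n$ is an admissible module (\cite{Em1},~\cite{CE3}). Let $\He$ be the polynomial
algebra over $\OL$ on the Hecke operators at the primes $w\nmid p$ at which $D$ is
split and $K^p$ is hyperspecial. Then $\T_n$ is the image of $\He\otimes_{\OL}R$ in
$\End_G(\Htw_n)$, and so it is a finite commutative $R$-algebra.

Since $F$ has a complex place, $\Goo$ has no discrete series. By strong
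approximation, the tower $(Y_k)_{k\ge2}$ is a finite union of towers of the kind
considered in~\cite{CE1}, for the group $\mathrm{Res}_{F/\Q}\G$. It is proved there
that their completed cohomology has corank zero in every degree. In our notation,
\begin{equation}
\label{eqn:torsion}
\delta(\Htw_n)\le 3r\qquad\text{for all } n .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{theorem:second main}]
Let $W=\otimes_{v|p}W_v$ be the algebraic representation with respect to which $\pi$
is cohomological, and form $\sigma$ from the $\pi_v$ and the $W_v$ as in
Section~\ref{section:local}. There is an $\He$-equivariant Hochschild--Serre spectral
sequence (\cite{Em1},~\cite{CE3})
\begin{equation}
\label{eqn:ss}
E^2_{i,n}=H_i(K,\sigma\otimes\Htw_n)\Longrightarrow H_{i+n}(Y_0,\sigma),
\end{equation}
where $Y_0$ is regarded as an orbifold. Let $\p$ be the maximal ideal of $\He[1/p]$
attached to $\pi$. From now on we localize~(\ref{eqn:ss}) at $\p$, keeping the same
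notation for its terms.

We first compute the abutment. By the description of cohomology in terms of
automorphic forms (\cite{BW},~\cite{Harder}) and strong multiplicity one, only $\pi$
contributes to it. The representation $\pi$ occurs once in the discrete spectrum, its
$K^p$-invariants away from $p$ form a line, and $\tau_v$ occurs once in $\pi_v$. Its
relative Lie algebra cohomology, with respect to the full maximal compact subgroup, is
a product of local factors. The factor is a line in degree $0$ at a ramified real
place, a line in degree $1$ at a split real place, and a line in each of the degrees
$1$ and $2$ at a complex place. Therefore, for all integers $j$,
\begin{equation}
\label{eqn:binomial}
\dim_L H_{q_0+j}(Y_0,\sigma)_{\p}=\binom{r_2}{j}.
\end{equation}

The $n$th row of the spectral sequence consists of finitely generated modules over
the localization $\T_n[1/p]_{\p}$. By Lemma~\ref{lemma:koszul}(1), the whole row
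vanishes as soon as $E^2_{0,n}$ does. Let $n$ be the index of the lowest non-zero row.
Then $E^2_{0,n}$ is non-zero and equals the abutment in degree $n$, while the abutment
vanishes in lower degrees. By~(\ref{eqn:binomial}) we have $n=q_0$. No non-zero
differential enters or leaves the position $(1,q_0)$, so $E^2_{1,q_0}$ is a quotient
of the abutment in degree $q_0+1$. Hence
\begin{equation}
\label{eqn:low}
\dim_L E^2_{0,q_0}=1,\qquad \dim_L E^2_{1,q_0}\le r_2 .
\end{equation}

Let $x$ be the maximal ideal of $\T[1/p]$ which annihilates the line $E^2_{0,q_0}$.
It lies over $\p$. By Lemma~\ref{lemma:koszul}(1), every term in the row $n=q_0$ is
supported at $x$ alone, and so is equal to its completion at $x$. With $Q$ and
$u_1,\dots,u_{2r}$ as in Lemma~\ref{lemma:koszul}(2), applied to $N=\Htw_{q_0}$ and
$T=\T$, we obtain
$$E^2_{i,q_0}=H_i(u_1,\dots,u_{2r};Q)=\Tor_i^A(Q,L),\qquad A:=L[[u_1,\dots,u_{2r}]].$$
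Let $\mathfrak a$ be the maximal ideal of $A$. The module $Q$ is $\mathfrak a$-adically
separated, and $Q/\mathfrak aQ$ is a line by~(\ref{eqn:low}). So $Q\simeq A/J$ for an
ideal $J\subseteq\mathfrak a$. The $A$-algebra $\widehat{\T}_x$ acts faithfully on
$Q$, and $\End_A(Q)=A/J$. It follows that $\widehat{\T}_x=A/J$. Moreover
$J/\mathfrak aJ=\Tor_1^A(Q,L)$ has dimension at most $r_2$, again by~(\ref{eqn:low}).
Thus $J$ is generated by $r_2$ elements $f_1,\dots,f_{r_2}$, and Krull's theorem gives
$\dim\widehat{\T}_x\ge2r-r_2$.

Lemma~\ref{lemma:koszul}(3) and~(\ref{eqn:torsion}) now give
\begin{equation}
\label{eqn:chain}
3r\ \ge\ \delta\bigl((\Htw_{q_0})_{\tf}\bigr)\ \ge\ \dim\widehat{\T}_x+r+1\ \ge\ 3r+1-r_2 .
\end{equation}
In particular $\dim\widehat{\T}_x\le2r-1$, so $J\ne0$.

Suppose finally that $r_2=1$. Then $J$ is principal and non-zero, so $E^2_{i,q_0}$ is
a line for $i=0,1$ and vanishes for $i\ge2$. By~(\ref{eqn:binomial}), these two lines
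account for the whole abutment. If there were a non-zero row above $q_0$, then for the
lowest such row the non-zero term $E^2_{0,n}$ would survive to the abutment, which is
impossible. Hence $E^2_{0,n}=0$ for all $n\ne q_0$. If the character of $\He\otimes R$
defined by $x$ factored through $\T_n$, it would give a point lying over $\p$ and over
the support of $M$. By Lemma~\ref{lemma:koszul}(1), this point would lie in the support
of $E^2_{0,n}$. So this can happen only for $n=q_0$.
\end{proof}

To deduce Theorem~\ref{theorem:main} we need one form to which
Theorem~\ref{theorem:second main} applies.

\begin{lemma}
\label{lemma:cm}
There is a cuspidal automorphic representation of $\PGL_2(\A_F)$ of cohomological
type which is supercuspidal at every prime above $p$.
\end{lemma}

\begin{proof}
Choose an imaginary quadratic field $\K$ in which $p$ is inert. It is not contained in
$F$, since $p$ splits completely in $F$. Let $\psi$ be a unitary Hecke character of
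$\K$ which gives a newform of weight two with trivial character. After multiplying
$\psi$ by a ring class character of sufficiently large $p$-power conductor, we may
assume that its component at $p$ differs from its Galois conjugate. Let $\pi$ be the
automorphic induction to $F$ of $\psi\circ N_{F\K/\K}$~\cite{JL}. Its parameter is the
restriction to the Weil group of $F$ of the representation induced from $\psi$. This
parameter has trivial determinant, is of weight two at each infinite place, and is
irreducible at each $v|p$ because $F_v=\Q_p$. So $\pi$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
Take $\pi$ as in Lemma~\ref{lemma:cm}, and let $K^p$ be the level of its newvector
away from $p$. By~(\ref{eqn:chain}),
$$\delta\bigl((\Htw_{q_0})_{\tf}\bigr)\ge3r+1-r_2 .$$
The same holds at every smaller tame level, since transfer is injective on the
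$\OL$-torsion free quotients. This is the assertion about codimension. By
Lemma~\ref{lemma:cut}(2), we have $\delta(\Htw_{q_0}/\varpi)\ge3r-r_2$. This module
embeds in $H_{q_0}(C/\varpi)$, so Lemma~\ref{lemma:growth} gives
$$\dim H_{q_0}(Y_k,\F_p)\gg p^{(3r-r_2)k}\asymp V_k^{\,1-r_2/(3r)} .\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:third main}]
We first show that $\Htw_1$ embeds in a $\La$-module of projective dimension at most
one. If $Y_2$ is not compact, we may take $C$ to lie in degrees $0$, $1$ and $2$. The
submodule $\Htw_2$ of $C_2$ is torsion by~(\ref{eqn:torsion}), and hence zero. So
$\Htw_1$ embeds in the cokernel of the injection $C_2\rightarrow C_1$.

If $Y_2$ is compact, Poincar\'e duality gives a spectral sequence
$$\Ext^i_{\La}(\Htw_n,\La)\Longrightarrow\Htw_{3-i-n},$$
where right modules are turned into left modules by inversion in $K_2$. The module
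$\Htw_0$ is finite over $\OL$, so it has codimension at least $3r\ge6$ and plays no
part in total degree at most two. Therefore $\Htw_2=\Hom(\Htw_1,\La)$, which vanishes
by~(\ref{eqn:torsion}), and $\Htw_1\simeq\Ext^1(\Htw_1,\La)$. Dualizing a finite free
presentation of the torsion module $\Htw_1$ gives an injection of finite free modules
whose cokernel contains $\Ext^1(\Htw_1,\La)$. This proves the claim.

A module $N$ with $\Hom(N,\La)=\Ext^1(N,\La)=0$ has no non-zero map to the cokernel of
an injection of finite free modules. Together with~(\ref{eqn:torsion}), this shows that
\begin{equation}
\label{eqn:pure}
\delta(N)=3r\quad\text{for every non-zero submodule $N$ of $\Htw_1$.}
\end{equation}

Let $\q$ be a minimal prime of $\T$. Since $\m(\Htw_1)$ is a faithful finitely
generated $\T$-module, $\q$ is one of its associated primes. Let $N$ be the submodule of
$\Htw_1$ killed by $\q$. Then $\m(N)_{\q}\ne0$ and $\dim\m(N)=\dim\T/\q$. By
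Lemma~\ref{lemma:dimension}(1) and~(\ref{eqn:pure}), we have $\dim\T/\q\ge2r$.

Suppose that $\m(N)e$ were killed by some $t\in\T$ outside $\q$. Then $tN$ would be a
non-zero submodule of $\Htw_1$ with $\m(tN)e=0$, and Lemma~\ref{lemma:dimension}(3)
would contradict~(\ref{eqn:pure}). Thus $\dim\m(N)e=\dim\T/\q$, and
Lemma~\ref{lemma:dimension}(2) gives $\dim\T/\q\le2r$.
\end{proof}

\begin{remark}
{\em
Theorem~\ref{theorem:main} produces a large amount of torsion. Let $W$ be an
irreducible algebraic representation whose two weights at some complex place differ,
and let $W^{\circ}$ be a $K$-stable lattice in it. The rational cohomology of $Y_k$
with coefficients in $W$ injects into that of the Borel--Serre boundary
(\cite{BW},~\cite{Harder}). The boundary has $O(p^{2rk})$ components, each with
virtually polycyclic fundamental group of bounded Hirsch length, so this cohomology has
dimension $O(p^{2rk})$. On the other hand, $K_k$ acts trivially on $W^{\circ}/\varpi$
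for large $k$, and $3r-r_2>2r$. By the universal coefficient theorem,
$$\log\bigl|H_{q_0-1}(Y_k,W^{\circ})_{\mathrm{tors}}\bigr|
+\log\bigl|H_{q_0}(Y_k,W^{\circ})_{\mathrm{tors}}\bigr|
\gg V_k^{\,1-r_2/\dim(\Goo)} .$$
}
\end{remark}

\begin{example}
{\em
Let $F=\Q(\sqrt[3]{2})$, $p=31$ and $\G=\PGL_2$. The $Y_k$ have dimension five, and
$q_0=2$. Every cusp form of cohomological type which is supercuspidal at the three
primes above $31$ lies in a family of dimension exactly five, and this is the dimension
predicted by Galois deformation theory. For small tame level we have
$$\dim H_2(Y_k,\F_{31})\gg31^{8k},$$
while the bound of~\cite{CE1} reads $\dim H_2(Y_k,\Q)\ll31^{8k}$. Since
$(\Htw_2)_{\tf}$ has codimension exactly one, the latter exponent cannot be lowered by
a better estimate for the codimension of completed homology. The same is true for every
field with one complex place.
}
\end{example}

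\begin{question}
{\em
When $r_2\ge2$, is the sequence $f_1,\dots,f_{r_2}$ of
Theorem~\ref{theorem:second main} regular? By~(\ref{eqn:chain}), a positive answer
would follow from the remaining half of the conjecture of Calegari and Emerton. The
first case is that of a totally complex quartic field, where $\dim\widehat{\T}_x$ is
either $6$ or $7$ and is expected to be $6$.
}
\end{question}

\end{document}
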